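# Diffusion in a Poisson gas of ellipsoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the billiard among Poisson distributed, possibly overlapping, random ellipsoids in $\mathbb R^d$, $d\ge3$. We prove that at every sufficiently small fixed density the trajectory converges under diffusive scaling to a nondegenerate Brownian motion, outside an event of small probability on which the limit is zero. There is no Boltzmann–Grad limit, no noise and no assumption on the horizon or the singularities. The proof finds an exactly reversible random walk inside the billiard and shows that its jumps have a finite second moment. The second step requires some of the ellipsoids to be thin, so identical balls are not covered.

## 1. Introduction

In 1905 Lorentz [Lo] modelled an electron in a metal by a point particle reflected from fixed, randomly placed convex obstacles. The basic problem about this model is to show that the particle diffuses.

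For periodic obstacles much is known. Bunimovich and Sinai [BS] proved convergence to Brownian motion in the plane when free flights are bounded. Bálint and Tóth [BT] treated higher dimensions under a hypothesis on the complexity of the singularities; see [Sz] for a survey and [SB] for recent work in dimension three. These proofs pass to a compact quotient, which a random configuration does not have.

For Poisson obstacles, the classical results let the density $\lambda$ tend to zero. Gallavotti [Ga], Spohn [Sp], and Boldrighini, Bunimovich and Sinai [BBS] obtained a Markov flight process on the scale of the mean free time. Lutsko and Tóth [LT] obtained Brownian motion for balls in $\mathbb R^3$, for up to $o((\lambda\log\lambda)^{-2})$ mean free times. At fixed density and for unbounded times, recollisions cannot be discarded. We refer to [DL, Section 5.6.3] for a discussion of the problem.

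Let $A$ be a random symmetric matrix with eigenvalues $0<s_1\le\dots\le s_d\le1$, whose law is invariant under orthogonal conjugation. Assume that, for $0<t<1/2$,
$$
\Pr(s_1\ge\tfrac12)>0,\qquad \Pr(s_1\le t)\le Ct,\qquad \Pr(s_1\le t,\ s_2\ge\tfrac12)\ge ct. \tag{A}
$$
A *grain* is a translate of the image of the closed unit ball under $A$. Let $\omega$ be a Poisson process of grains, with centres of intensity $\lambda$ and independent shapes. The particle $X_t$ moves at unit speed and is reflected specularly by the grains. Under $\mathbb P$ it starts at the origin with a uniform velocity, and $\omega$ is conditioned not to cover the origin.

**Theorem 1.** *Let $d\ge3$ and assume (A). For every sufficiently small $\lambda>0$ there are $\sigma\in(0,\infty)$ and an event $I$ of positive probability such that:*

1. *conditionally on $I$, the process $(T^{-1/2}X_{Tt})_{t\ge0}$ converges in law as $T\to\infty$, for the locally uniform topology, to $\sigma$ times a standard Brownian motion;*
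2. $\mathbb P(I^c,\ \sup_{t\le T}|X_t|\ge T^{2/5})\to0$ *as* $T\to\infty$.

*Moreover, $\mathbb P(I)\to1$ as $\lambda\to0$.*

An exceptional event is unavoidable, since grains may enclose the origin. Assumption (A) holds if the semi-axes are independent and uniform on $(0,1)$. It also holds for unit balls of which an arbitrarily small proportion is replaced by such ellipsoids. It fails for identical balls, and we do not prove the theorem in that case. We know of no earlier diffusive limit at fixed density for Poisson obstacles of any shape in these dimensions.

### A random walk on the scatterers

A collision is described by a point $q$ on the uncovered boundary of a grain, with outer normal $n$, and an outgoing velocity $v$. The collision map preserves the Liouville measure $\mu_\omega=\langle v,n\rangle\,dq\,dv$. For a translation invariant function $F$ of the environment and the two-sided trajectory, put
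$$
\mathbb Q(F)=\mathbb E\int F\,\mathbf 1\{\text{the grain hit at time }0\text{ is centred in }[0,1)^d\}\,d\mu_\omega ,
$$
with $\omega$ unconditioned. This Palm measure has mass at most $C\lambda$ and is invariant under the collision map.

**Theorem 2.** *For small $\lambda$ one can select, in a stationary way and using independent extra randomness, certain collisions called cuts. Each cut has a state, which consists of the grain hit and a sign. For almost every $\omega$, under $\mu_\omega$ restricted to trajectories with a cut at time $0$, the successive states form a reversible Markov chain.*

Two ideas behind this are old. Returns to a set with product structure are the basis of Young's towers [Yo]. Replacing infinite memory by a memory of random finite length is due to Kalikow [Ka]; see also [CFF]. We choose the product sets and the memories to be symmetric under time reversal, so that the Kipnis–Varadhan theory [KV, DFGW] applies.

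### Long excursions

To use that theory we need square integrable jumps. An *excursion* is the piece of trajectory between consecutive cuts.

**Theorem 3.** *For small $\lambda$ there is $C_\lambda$ such that, for all $k\ge1$,*
$$
\mathbb Q(\text{there is a cut at time }0\text{ and the next excursion has diameter}\ge k)\le C_\lambda k^{-5/2}.
$$

As for random walks in random environment, we place a favourable configuration in unexplored territory. The difficulty is that the explored region may grow so gradually that every new obstacle is first hit at a grazing angle. A thin ellipsoid, however, deflects sharply even a ray that barely penetrates it. This is the only use of the last condition in (A).

### Organization of the paper

Section 2 writes the Liouville measure as a product of almost local weights. Theorem 2 follows in Section 3. Section 4 constructs a well-connected infinite component for the walk. Theorem 3 is proved in Section 5 and Theorem 1 in Section 6. Section 7 lists open questions.

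### Notation

We write $\lambda=\varepsilon/L$. The small number $\varepsilon$ is fixed in Section 4, and $L$ is then taken large. Constants $c,C$ depend only on $d$ and the law of $A$, unless a subscript $\varepsilon$ or $L$ says otherwise. The smallest semi-axis of a grain $G$ is $s(G)$, and $G$ is *round* if $s(G)\ge1/2$.

If $\ell$ is the length of the first flight and $\Phi_t$ is the flow, then $c\le\mathbb Q(\ell)\le C$ and
$$
\mathbb P(F)=\mathbb Q\Big(\int_0^\ell F\circ\Phi_t\,dt\Big)\Big/\mathbb Q(\ell). \tag{1}
$$
Tangencies and hits of two grains at once have measure zero. By Poincaré recurrence, collisions do not accumulate. *Kac's inequality* refers to the following bound: for an event $E$ and $F\ge0$, the $\mathbb Q$-integral over $E$ of the sum of $F$ along the orbit before its return to $E$ is at most $\mathbb Q(F)$. We freely use the Mecke formula [LP] and the strong Markov property of Poisson processes for stopping sets [Zu].

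## 2. The variational argument

### Strings

An *itinerary* is a sequence $G_0,\dots,G_N$ of grains of $\omega$ in which consecutive terms differ. Let $c_j$ be the centres, and let $e_j^\pm$ be the unit vector from $c_j$ towards $c_{j\pm1}$. An index $0<j<N$ is a *junction* if
$$
G_j\text{ is round},\qquad |c_{j\pm1}-c_j|\ge L,\qquad |e_j^-+e_j^+|\ge1 .
$$
A *string* is an itinerary with $|c_1-c_0|\ge L$ and $|c_N-c_{N-1}|\ge L$, together with pinned points $q_0\in\partial G_0$ and $q_N\in\partial G_N$. Its *nodes* are its junctions and its two ends. They divide it into *blocks*, with block $i$ running from node $i$ to node $i+1$.

A *polygon* of the string minimizes $\sum|q_{j+1}-q_j|$ over $q_j\in G_j$, $0<j<N$. It may pass through grains. (Length minimization is a classical tool for such billiards; see [BFK].) The problem is convex, and its minimizers are characterized by
$$
q_{j+1}-q_j=\ell_jv_j,\qquad v_j-v_{j-1}=\kappa_jn_j,\qquad \ell_j,\kappa_j\ge0,\quad |v_j|\le1. \tag{2}
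$$
Here $|v_j|=1$ if $\ell_j>0$. If $\kappa_j>0$, then $q_j\in\partial G_j$ and $n_j$ is the outer normal there. True trajectories satisfy (2).

A step adjacent to a node has length at least $L/2$, and its direction is within $4/L$ of the direction between the centres. Hence, at a junction,
$$
\tfrac12\le\kappa_j\le2,\qquad \langle v_j,n_j\rangle=-\langle v_{j-1},n_j\rangle=\kappa_j/2 .
$$

If $G$ has matrix $A$ and outer normal $n$ at $q$, then
$$
\langle q-x,n\rangle\ge\tfrac12|An|\,|q-x|^2\qquad(x\in G). \tag{3}
$$
Indeed, centre $G$ at $0$ and write $x=Au$ and $q=Au_0$, where $u_0=An/|An|$. The left side is $|An|(1-\langle u,u_0\rangle)\ge\frac12|An||u-u_0|^2$, and $\|A\|\le1$.

**Lemma 4.** *Suppose that two strings have the same grains from index $k$ to index $l$. Let $\delta q_j,\delta v_j$ be the differences between their polygons. With $\ell_j,\kappa_j$ taken from either polygon,*
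$$
\frac12\sum_{k\le j<l}\ell_j|\delta v_j|^2+\frac12\sum_{k<j<l}\kappa_js(G_j)|\delta q_j|^2\le\langle\delta q_l,\delta v_{l-1}\rangle-\langle\delta q_k,\delta v_k\rangle. \tag{4}
$$
*If $k<j<l$ are consecutive nodes, then $|\delta q_j|\le4L^{-1/2}\max(|\delta q_k|,|\delta q_l|)$.*

*Proof.* For $|v|=1$ and $|v'|\le1$ we have $\langle v,v-v'\rangle\ge\frac12|v-v'|^2$. Therefore
$$
\langle\delta q_{j+1}-\delta q_j,\delta v_j\rangle\ge\tfrac12\ell_j|\delta v_j|^2 .
$$
Likewise (3) gives $\langle\delta q_j,\delta v_j-\delta v_{j-1}\rangle\ge\frac12\kappa_js(G_j)|\delta q_j|^2$. The sum of these inequalities telescopes to (4).

For consecutive nodes, bound each term on the right by $\frac L4|\delta v|^2+\frac1L|\delta q|^2$. The first and last steps absorb the velocity terms. This leaves $\frac18|\delta q_j|^2\le(|\delta q_k|^2+|\delta q_l|^2)/L$. ∎

### Weights

A step is *free* if it has positive length, leaves $\partial G_j$ transversally outwards, reaches $\partial G_{j+1}$ transversally from outside, and meets no other grain. A block is free if all its steps are. By (4), two polygons of one string agree at every vertex where one of them has $\kappa_j>0$. So the junction points and the free blocks do not depend on the choice of polygon. The polygon is a true trajectory exactly when all blocks are free.

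Let $\mathrm{II}_j$ be the second fundamental form of $\partial G_j$ at $q_j$. Its eigenvalues lie between $s(G_j)$ and $s(G_j)^{-2}$. Let $\Pi_j$ be the projection onto $v_j^\perp$. For a free block from $k$ to $l$, consider the quadratic form in tangent vectors $u_j$ at $q_j$,
$$
\sum_{k\le j<l}\ell_j^{-1}|\Pi_j(u_{j+1}-u_j)|^2+\sum_{k<j<l}\kappa_j\mathrm{II}_j(u_j). \tag{5}
$$
Let $F(u_k,u_l)$ be its minimum over the interior variables. Let $\beta$ be the absolute value of the determinant of the off-diagonal block of $F$. For a block that is not free, put $F=0$ and $\beta=0$. Setting the interior variables to zero shows that $0\le F\le\frac4L(|u_k|^2+|u_l|^2)$.

Now index by nodes. On the sum of the tangent spaces at the junctions, let $\Lambda$ be block diagonal with entries $\Lambda_i=\kappa_i\mathrm{II}_i$, so that $\frac14\le\Lambda\le8$. Put
$$
M=\Lambda^{-1/2}\Big(\sum_iF_i\Big)\Lambda^{-1/2},
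$$
with the variables at the two ends set to zero. Then $M$ is block tridiagonal and $\|M\|\le32/L$. Define $\chi_i=0$ at the ends, and at a junction
$$
\chi_i=\log\det\Lambda_i+\sum_{p\ge1}\frac{(-1)^{p+1}}p\operatorname{tr}(M^p)_{ii}. \tag{6}
$$
The *weight* of block $i$ is $\varphi_i=\beta_i\,e^{-(\chi_i+\chi_{i+1})/2}$. Reversing a string does not change its weights.

**Lemma 5.** *In the coordinates $(q_0,q_N)\in\partial G_0\times\partial G_N$, the Liouville measure of the trajectories with a given itinerary is $\prod_i\varphi_i\,dq_0\,dq_N$.*

*Proof.* The product vanishes unless the polygon is a trajectory, and that trajectory is unique. We have $\mu_\omega=dq_0\,dp_0$, where $p_0$ is the tangential part of $v_0$. Also, $-p_0$ is the gradient in $q_0$ of the minimal length. So the density is the absolute determinant of the mixed Hessian of the minimal length in $(q_0,q_N)$.

Up to diagonal terms at the ends, the Hessian of the length in all vertices is (5), summed over the whole string. Eliminate the interior variables of a block tridiagonal form one at a time. The determinant of the remaining off-diagonal block is, up to sign, the product of the original off-diagonal determinants divided by the determinant of the interior part (compare [MM]). Within one block this gives
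$$
\beta=\frac{\prod_j|\langle v_j,n_j\rangle\langle v_j,n_{j+1}\rangle|\,\ell_j^{1-d}}{\det(\text{interior part of (5)})}>0. \tag{7}
$$
Eliminating the junction variables next gives $\prod_i\beta_i/(\det\Lambda\,\det(1+M))$. This equals $\prod_i\varphi_i$. ∎

For a two-sided trajectory with infinitely many junctions in both directions, define $\varphi_i$ by the same series. It is the limit of the weights of block $i$ in longer and longer pieces of the trajectory.

### Locality

The *margin* of a flight is the minimum of the following numbers: $1$; its length; the values of $|\langle v,n\rangle|$ and $s(G)$ at its two ends; its distance from all other grains. The margin $\Delta_i$ of a block with $N_i$ flights is the minimum of $1/N_i$ and the margins of its flights.

Let $\mathbb Q_J$ be the restriction of $\mathbb Q$ to trajectories with a junction at time $0$. It is invariant under the shift to the next junction.

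**Lemma 6.** $\mathbb Q_J(\Delta_0<\delta)\le C\delta$ *for* $0<\delta\le1$.

*Proof.* By Kac's inequality, $\mathbb Q_J(N_0)\le C$, and it remains to bound the $\mathbb Q$-measure of the event that the first flight has margin less than $\delta$. For angles and semi-axes, the bound follows from the definition of $\mathbb Q$, its invariance and (A). The grains that miss the starting point but meet the first $\delta$ units of the ray have intensity at most $C\lambda\delta$. Finally, deleting a grain that the flight misses does not change the flight. So by the Mecke formula, a miss by less than $\delta$ has measure at most $C\lambda\delta\,\mathbb Q(1+\ell)$. ∎

The *$r$-window* of block $i$ consists of the itineraries of those blocks $i-r,\dots,i+r$ that exist. At each of its two extreme nodes it also records either that the node is a junction, or the pinned point. Let $\varphi_{i,r}$ be the infimum of the weight over all blocks, in all strings, with the same $r$-window. Such infima are universally measurable, which suffices here. Then $\varphi_{i,r}$ increases with $r$ and is at most $\varphi_i$. Put $\varphi_{i,-1}=0$.

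**Lemma 7.** *There is $\alpha>0$, depending only on $d$, with the following property for large $L$. Consider a two-sided trajectory, or a string that is a piece of one. If $r\ge2$ and $\Delta_j\ge L^{-2\alpha r}$ whenever $|j-i|\le r/2$, then*
$$
\varphi_{i,r}\ge(1-C_1L^{-2\alpha r})\,\varphi_i .
$$

*Proof.* It suffices to treat finite pieces. Take a second string with the same $r$-window. At the extreme nodes the polygons differ by at most $2$, and they agree at a pinned end. Iterating Lemma 4, at the nodes of the blocks with $|j-i|\le r/2$ they differ by at most
$$
\eta=2(16/L)^{r/4}\le2L^{-r/5}.
$$

Fix such a block and put $\Delta=L^{-2\alpha r}$. The right side of (4) is at most $4\eta$. On the trajectory, $\ell_j\ge\Delta$ and $\kappa_js(G_j)\ge2\Delta^2$. So all vertices and velocities in the block differ by at most $\zeta=(8\eta)^{1/2}/\Delta$. By (2), the $\kappa_j$ and $n_j$ differ by at most $C\zeta/\Delta$. If $\zeta\le c\Delta^2$, the block is therefore free in the second string, with margin at least $\Delta/2$.

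Identify corresponding tangent spaces by the rotations taking one normal to the other. The entries of (5) are bounded by a fixed power of $1/\Delta$, and they change by at most $C\zeta$ times such a power. The interior part of (5) is at least $c\Delta^2$ and has at most $1/\Delta$ diagonal blocks. Using (7), we see that $F$, $\log\beta$ and the adjacent $\Lambda$'s change by at most $C\eta^{1/2}\Delta^{-C_0}$, for some $C_0\ge3$ independent of $\alpha$.

Take $\alpha=1/(20(C_0+1))$. Then this change is at most $CL^{-2\alpha r}$, and $\zeta\le c\Delta^2$ holds for large $L$. In $\chi_i$ and $\chi_{i+1}$, the terms of (6) with $p\le r-2$ involve only the blocks just considered. The other terms sum to at most $C(32/L)^{r-1}$ in either string. Thus $\log\varphi_i$ changes by at most $CL^{-2\alpha r}$. ∎

## 3. A reversible walk on the scatterers

Attach to every flight an independent uniform variable on $[0,1]$, and include these variables in $\mu_\omega$, $\mathbb Q$ and $\mathbb P$. Let $U_i$ be the variable of the first flight of block $i$. The *radius* of the block is
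$$
R_i=\min\{r\ge0:\varphi_{i,r}\ge U_i\varphi_i\}.
$$
Given the trajectory, the radii are independent, and $R_i=r$ with probability $(\varphi_{i,r}-\varphi_{i,r-1})/\varphi_i$.

Let $R_i^*$ be the least $r\ge2$ for which the hypothesis of Lemma 7 holds and $U_i\le1-C_1L^{-2\alpha r}$. Then $R_i\le R_i^*$, and this remains true for radii computed in finite pieces of the trajectory. By Lemma 6,
$$
\mathbb Q_J(R_0^*>r)\le CL^{-\alpha r}. \tag{8}
$$
In particular $R^*_i=o(|i|)$ almost everywhere.

A junction $j$ is a *turn* of sign $+$ if both $e_j^-$ and $e_j^+$ lie in the cap $\{e:\langle e,e_1\rangle\ge\frac12\}$, where $e_1$ is the first coordinate vector. Turns of sign $-$ are defined with $-e_1$. The *state* of a turn is its grain together with its sign. Any two steps of length at least $L$ that leave a round grain in the same cap form a junction. Thus, given the state, being a turn puts no joint constraint on the past and the future.

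A node is *covered* by block $i$ if the $R_i$-window of that block contains both blocks adjacent to the node. A *cut* is a turn that is not covered by any block. Let $\pi(a)$ be the $\mu_\omega$-measure of the trajectories having a cut with state $a$ at time $0$. Note that $\pi(a)\le C$.

An *arc* $\gamma$ from $a$ to $a'$ is an itinerary between the grains of these states, with a radius $r_i$ for each block. Its two end steps must have length at least $L$ and, seen from the end grains, lie in the caps of $a$ and $a'$. All its windows must stay inside it. Regarding both ends as junctions, put
$$
K(\gamma)=\prod_i(\varphi_{i,r_i}-\varphi_{i,r_i-1}).
$$
This quantity is multiplicative under concatenation and invariant under reversal.

**Proposition 8.** *For almost every $\omega$ and every arc $\gamma$ from $a$ to $a'$, the trajectories that have a cut with state $a$ at time $0$, then follow $\gamma$ with its radii, and have a cut with state $a'$ at its end, have $\mu_\omega$-measure*
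$$
\sqrt{\pi(a)}\;K(\gamma)\,\sqrt{\pi(a')}. \tag{9}
$$

*Proof.* Stop the trajectory one flight after the $n$th junction following $\gamma$. Stop it backwards one flight before the $n$th junction preceding $\gamma$. Regard this piece as a string, and compute radii from its own weights, using the same $U_i$. Let $E_n$ be the event in the statement for these radii.

By Lemma 5, the joint density of the itinerary, the pinned points and the radii is
$$
\prod_i(\varphi_{i,r_i}-\varphi_{i,r_i-1}).
$$
The formula is also correct for strings that are not trajectories, since then some $\varphi_i$ vanishes.

On $E_n$ no window crosses either end of $\gamma$. Each factor therefore depends only on the part before $\gamma$, on $\gamma$, or on the part after $\gamma$. The constraints on these three parts are separate. Summing over the outer itineraries and radii, and integrating over the pinned points, gives
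$$
\mu_\omega(E_n)=Z_n(a)\,K(\gamma)\,Z_n(a').
$$
The same function $Z_n$ appears on both sides because weights are invariant under reversal.

For each fixed block, the radius computed in the piece equals $R_i$ for all large $n$, almost everywhere. The bound $R_i^*=o(|i|)$ controls the distant blocks uniformly in $n$. So $\mathbf 1_{E_n}$ converges almost everywhere to the indicator of the event in the statement. For the empty arc this yields $Z_n(a)^2\to\pi(a)$, and (9) follows. ∎

*Proof of Theorem 2.* By recurrence, almost every trajectory with a cut has infinitely many in both directions. If both ends of $\gamma$ are cuts, then whether an inner node is a cut depends on $\gamma$ alone. Call a nonempty arc *irreducible* if no inner node is a cut. By (9) and multiplicativity, the successive irreducible arcs form a Markov chain. From $a$, an arc $\gamma$ ending at $a'$ is chosen with probability $K(\gamma)\sqrt{\pi(a')/\pi(a)}$. Hence the states perform the random walk with conductances
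$$
\mathsf c(a,a')=\sqrt{\pi(a)\pi(a')}\sum_{\gamma:a\to a'\text{ irreducible}}K(\gamma),
$$
which are symmetric. ∎

## 4. The backbone

Two round grains *see each other* if their centres are at distance in $[L,20dL]$ and no other centre lies within distance $3$ of the segment joining them. A block is *clear* if it is a single step between two junctions whose grains see each other. A clear block is free in every string. By (6) and (7), its weight always lies between $cL^{1-d}$ and $CL^{1-d}$. So there is $c_1>0$ such that, for clear blocks,
$$
\varphi_{i,0}\ge cL^{1-d},\qquad\text{and}\qquad U_i\le c_1\ \Longrightarrow\ R_i=0. \tag{10}
$$

Tile space by cubes $Q_x$, $x\in\mathbb Z^d$, of side $L$. Give the tiling an independent uniform offset, regarded as part of the environment. The environment remains stationary and ergodic. Let $V_x^+$ be the set of states of sign $+$ whose round grain is centred in $Q_x$. Let $V_x^-$ be the set of states of sign $-$ centred in $Q_x+10dLe_1$. These sets have mean size $\bar N=c\varepsilon L^{d-1}$.

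A state in $V_x^\pm$ is *typical* if it sees at least three quarters of $V_y^\mp$ for each $y$ with $|y-x|_1\le1$. The site $x$ is *open* if $V_x^+$ and $V_x^-$ each have at least $\bar N/2$ elements, of which at least three quarters are typical. The *backbone* consists of the typical states of the sites in infinite open clusters.

We will need to find the backbone after part of the environment has been explored.

**Lemma 9.** *There is $\vartheta(\varepsilon)$, tending to $0$ with $\varepsilon$, for which the following holds. Let the environment consist of a deterministic set $\omega_0$ and of the Poisson grains centred outside a deterministic set $W$. Suppose that each cube of side $L$ contains at most $B$ centres of $\omega_0$ and volume at most $BL$ of $W$. For $L\ge L_0(B,\varepsilon)$:*

1. *each site is open with probability at least $1-C\varepsilon$;*
2. *if $G\in\omega_0$ is round and its centre is at distance at least $\sqrt L$ from the other centres of $\omega_0$, then each state of $G$ lies in the backbone with probability at least $1-\vartheta(\varepsilon)$.*

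*For the second claim, the hypotheses need only hold within distance $CL$ of an orthant with apex at the centre of $G$.*

*Proof.* The sizes of the $V_x^\pm$ are $(1+o(1))\bar N$ in probability as $L\to\infty$. Take uniform points in two cubes that are compared in the definition of typical. The $3$-neighbourhood of the segment between them has volume at most $CL$. It contains a Poisson centre with probability at most $C\varepsilon$, and a centre of $\omega_0$ with probability $o(1)$. The same holds, disregarding $G$ itself, if one of the points is the centre of $G$.

The Mecke formula and Markov's inequality give the first claim. They also show that a state of $G$ is typical with probability at least $1-C\varepsilon$.

Openness has a range of dependence bounded in terms of $d$. By [LSS], the open sites dominate independent percolation with a parameter that tends to $1$ as $\varepsilon\to0$. A Peierls argument in the orthant gives the second claim. ∎

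Fix $\varepsilon$ so small that $\vartheta(\varepsilon)\le1/2$ and the following standard facts hold in the unconditioned environment. There is a unique infinite open cluster. Moreover, the distance within that cluster between two of its consecutive sites on a coordinate line has all moments. Both follow from the Peierls bound for $*$-connected sets of closed sites and the connectedness of their outer boundaries [Ti].

For an open site $x$, let $\pi_x$ be the minimum of $\pi$ over its typical states.

**Lemma 10.** *For large $L$, we have $\mathbb E[\pi_x^{-2};\,x\text{ open}]<\infty$.*

*Proof.* Let $a$ be a typical state of the open site $x$. Every typical state in $V_x^\pm$ sees at least $\bar N/4$ typical states of $V_x^\mp$. Consider itineraries that make $n+1$ such steps on each side of $a$. There are at least $(\bar N/4)^{2n+2}$ of them.

Their inner blocks are clear. Their end blocks have weight at least $cL^{1-d}$ when the pinned points face the neighbouring grains, which holds on sets of area at least $c$. By Lemma 5 and (10), the trajectories that follow one of these itineraries and have $R_i=0$ for $-n\le i<n$ have measure at least $c_\varepsilon^{n+1}$. The constant $c_\varepsilon<1$ does not depend on $L$.

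Such a trajectory has a cut at $a$ unless $R_i\ge|i|$ for some $|i|\ge n$. Let $Y_n$ be the $\mu_\omega$-measure of the latter event, among trajectories starting at a junction centred in one of the two cubes. By (8), $\mathbb EY_n\le C_LL^{-\alpha n}$. Therefore
$$
\Pr\big(x\text{ open},\ \pi_x<\tfrac12c_\varepsilon^{n+1}\big)\le C_LL^{-\alpha n}c_\varepsilon^{-n}.
$$
The lemma follows once $L^\alpha>c_\varepsilon^{-3}$. ∎

Suppose that typical states in $V_x^+$ and $V_y^-$ see each other, where $x$ and $y$ are open and equal or adjacent. By (10), the conductance between them is at least $c_L\min(\pi_x,\pi_y)>0$. Any two typical states of $V_y^+$ see a common typical state of $V_y^-$. So typical states of $V_x^+$ and $V_y^+$ are joined by at most four such edges. The backbone thus lies in a single component of the network, which we call $\mathcal C$.

## 5. Excursion estimates

In this section the trajectory has law $\mathbb P$, or the normalized law $\mathbb Q$ with the initial grain centred at the origin. We write $\Pr$ for either. In both cases the grains far from the origin are Poisson and independent of the initial data.

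Let $k$ be large, and let $\tau$ be the first time at which $|X_t|_1=k$. Put
$$
T=k^{5/2},\qquad w=k^{9/10},\qquad m=\lfloor\gamma\log k\rfloor ,
$$
where $\gamma=\gamma(\varepsilon)>0$ is chosen below. At time $\tau$, one of the $2^d$ functions $\sum\pm x_i$ equals $k$. We describe the argument for the *height* $H(x)=\sum x_i$, with the coordinatewise order and $\mathbf 1=(1,\dots,1)$. The other sign patterns are treated identically, with the corresponding orthants.

### Proof outline

We divide the heights into layers of width $w$. A path of length at most $T$ cannot cross a layer without passing through many positions in which a thin grain would send it into an unexplored orthant. Some such position is almost certainly occupied. The particle then has probability at least $c_\varepsilon^m$ of running through $2m$ clear blocks of radius zero. Their middle node is a cut unless some radius exceeds $m$, which has measure $O(L^{-\alpha m})$. Since $c_\varepsilon$ does not depend on $L$, this error is much the smaller quantity.

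### Barriers

Let $\Xi$ be the set of unit vectors with all coordinates at least $1/(2\sqrt d)$. Call a unit vector $\nu$ *suitable* for a velocity $v$ if $\langle v,\nu\rangle\le-\rho$ and the reflection of $v$ in any normal within $\rho$ of $\nu$ lies in $\Xi$. Fix $\rho=\rho(d)$ so small that, for every $v$, the suitable vectors have measure at least $c$. To see that this is possible, take $\nu$ near $(v'-v)/|v'-v|$, with $v'$ well inside $\Xi$ and away from $v$. Put $b=2/\rho$ and $b'=30db$.

The next lemma is a continuum version of Lipschitz percolation [DDGHS].

**Lemma 11.** *For small $\lambda$, outside an event of probability at most $Ck^{-10}$, the following holds for every integer $h\in[k/2,k]$. There is a decreasing set $D_h\supset\{H\le h\}$ such that:*

1. *every $x\in D_h$ with $|x|_1\le2k$ satisfies $H(x)\le h+\log^2k$;*
2. *for every centre $y$, the cube $y+[-b',b']^d$ is contained in $D_h$ or disjoint from it.*

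*Proof.* Let $\Gamma$ be the smallest set of centres that contains those of height at most $h+2db'$ and, with each $y$, contains all centres $y'\le y+2b'\mathbf 1$. Put
$$
D_h=\{H\le h+db'\}\cup\bigcup_{y\in\Gamma}\{x:x\le y+b'\mathbf 1\}.
$$
If the cube around a centre $y$ meets $D_h$, then $y-b'\mathbf 1\in D_h$, and so $y\in\Gamma$. This proves the second property.

Suppose that $x\in D_h$ and $H(x)=h+r$ with $r>db'$. Then there are distinct centres $y_1,\dots,y_n$ with
$$
H(y_1)\le h+2db',\qquad y_i\ge y_{i+1}-2b'\mathbf 1,\qquad y_n\ge x-b'\mathbf 1 .
$$
Bound the indicator of the first condition by $e^{h+2db'-H(y_1)}$ and integrate over $y_1,\dots,y_n$ in turn. The expected number of such chains is at most
$$
e^{2db'-r}\sum_{n\ge1}(\lambda e^{2db'})^n\le Ce^{-r}.
$$
Since $D_h$ is decreasing, a union bound over $h$ and over integer points $x$ finishes the proof. ∎

### Launches

Let $h_j=k/2+jw$ for $0\le j<k^{1/10}/3$. A *launch in layer $j$* is a first collision with a grain, at a point $q$, such that:

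- $H(q)>h_j+\sqrt d$;
- it occurs by time $\tau\wedge T$ and before the height reaches $h_j+w/2$;
- the outgoing velocity lies in $\Xi$, and the outgoing ray meets no grain hit earlier;
- the orthant $O(q)=q+10b\mathbf 1+(0,\infty)^d$ is disjoint from the path so far.

**Lemma 12.** $\Pr(\tau\le T,\ H(X_\tau)=k,\ \text{some layer has no launch})\le C_Lk^{-10}$.

*Proof.* Fix a layer $j$. Let $\mathcal L$ be the set of all possible grains, whether in $\omega$ or not, that would produce a launch in this layer at the time when the path first meets them. Membership of a given grain is decided by the history before that time. So the compensator of the number of launches is the intensity measure of the part of $\mathcal L$ met so far. Consequently
$$
\Pr(\text{layer }j\text{ has no launch, and }\mathcal L\text{ has intensity}\ge u)\le e^{-u}. \tag{11}
$$
Assume that $\tau\le T$, that $H(X_\tau)=k$, and that the conclusion of Lemma 11 holds. We show that $\mathcal L$ then has intensity at least $k^{1/20}$ for large $k$. With (11), this proves the lemma.

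*Step 1: exposed points.* Take integers $h$ between $h_j+\log^3k$ and $h_j+w/3$, spaced $\lceil\log^3k\rceil$ apart. For each, let $p$ be the first point of the path outside the interior of $D_h$. Its height lies in $[h,h+\log^2k]$.

Every centre is at sup-distance at least $b'$ from $p$. The path before $p$ and all grains hit by it lie in $D_h$, while $p+(0,\infty)^d$ is disjoint from $D_h$. A ray from $q$ with direction in $\Xi$ enters $O(q)$ within distance $20b\sqrt d$ and stays there. Hence a possible grain contained in the ball $B(p,2b+1)$ belongs to $\mathcal L$, provided that it is first met by a flight begun before $p$ and reflects that flight into $\Xi$.

*Step 2: depths.* Let $Y$ be the union of the disjoint balls $B(p,1)$. Its volume is at least $cw/\log^3k$. For $y\in Y$, consider the first flight that meets the closed ball $B(y,2b)$. It begins before $p$ and crosses the ball along a full chord. Let $v$ be its velocity and $X_t$ its closest point to $y$. Write
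$$
X_t-y=(2b-\eta)\,n,\qquad |n|=1,\quad n\perp v .
$$
The number $\eta\in[0,2b]$ is the depth of the chord. For each flight, $dy=(2b-\eta)^{d-2}\,dt\,d\eta\,dn$. Since the path has length at most $T$, the points $y$ with $\eta<\eta_0$ have volume at most $CT\eta_0$. Choose
$$
\eta_0=c\,w/(T\log^3k)
$$
so that at least half of $Y$ has $\eta\ge\eta_0$. Keep only such $y$.

*Step 3: placing a thin grain.* Fix a flight. Take a matrix $A$ that has a suitable eigenvector $\nu$ with eigenvalue $s\le c_2\sqrt{\eta_0}$, and whose other eigenvalues are at least $1/2$. The small constant $c_2$ is chosen in Step 4. By (A) and rotation invariance, these matrices have probability at least $c\sqrt{\eta_0}$. For every unit vector $n\perp v$ we have $|An|\ge\rho/2=1/b$.

Let $x_n=A^2n/|An|$ be the point of the centred ellipsoid with normal $n$. Put $\eta'=\rho^2\eta/(16b)$, which is at most $\rho^2/8$. Associate with $y$ the grain with matrix $A$ and centre
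$$
z=X_t+\eta'n-x_n .
$$
By (3), this grain lies in the ball of radius $b$ around $X_t+(\eta'-b)n$. The centre of that ball is at distance $|b-(\eta-\eta')|\le b$ from $y$. So the grain lies in $B(y,2b)$, and no earlier flight meets it.

The projection of the centred ellipsoid onto $v^\perp$ is an ellipsoid with matrix $S$, where $|Sn|=|An|$ and $\rho/2\le S\le1$. The projection of $X_t-z$ is
$$
\zeta=S^2n/|Sn|-\eta'n .
$$
This is the point at depth $\eta'$ below the boundary point with normal $n$. The radii of curvature of the projected ellipsoid are at least $\rho^2/4\ge2\eta'$. Hence $(n,\eta')\mapsto\zeta$ is injective with Jacobian at least $c$. The same is then true of $y\mapsto z$.

*Step 4: the deflection.* We have
$$
|S^{-1}\zeta|^2=1-2\eta'/|Sn|+\eta'^2|S^{-1}n|^2\le1-\eta' .
$$
Apply the map $x\mapsto A^{-1}(x-z)$. The grain becomes the unit ball. The flight becomes a line at distance $|S^{-1}\zeta|$ from the origin, with direction $-\nu+O(s)$. So it enters the ball at a point $u$ with $\langle u,\nu\rangle\ge\sqrt{\eta'}-Cs$.

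The normal of the grain at the point of impact is proportional to
$$
A^{-1}u=s^{-1}\langle u,\nu\rangle\,\nu+O(1).
$$
If $c_2$ is small, this normal is within $\rho$ of $\nu$. The reflected velocity lies in $\Xi$, so the grain belongs to $\mathcal L$.

Grains obtained from different flights are different, since each is first met by its own flight. Summing over flights, the intensity of $\mathcal L$ is at least
$$
c\lambda\sqrt{\eta_0}\;w/\log^3k\ \ge\ c\lambda\,k^{1/10}/\log^5k .
$$
This exceeds $k^{1/20}$ for large $k$. ∎

### Zigzags

Let $f_\pm=\pm\frac35e_1+\frac45e_2$, where $e_1,e_2$ are coordinate vectors. Both have positive height. (For another sign pattern, replace $e_2$ by $-e_2$ if needed.)

At the first launch in layer $j$, call a grain *known* if it has been hit or its centre has height at most $h_j$. Say that layer $j$ *succeeds* if, after this launch:

- the next $2m+3$ collisions are with new round grains;
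- the first flight has length in $[C_2mL,(C_2m+1)L]$, where $C_2$ is a large constant;
- the following $2m+2$ flights have lengths in $[2L,3L]$, and directions alternately within $1/(20\sqrt d)$ of $f_+$ and $f_-$;
- no other unknown grain is centred within distance $4$ of these flights, and their uniform variables are at most $c_1$.

For large $C_2$, the new grains lie deep inside $O(q)$, away from all known grains. By (10), the trajectory then contains $2m$ consecutive clear blocks of radius zero, whose middle node is a turn. We call such a piece a *zigzag*. Its middle node is a cut unless it is covered by a block of radius greater than $m$. For large $k$, the zigzag is completed by time $2T$ and before $|X|_1$ reaches $2k$.

Let $\mathcal G_j$ be generated by the initial data, the offset of the tiling, the grains centred at height at most $h_j$, and the uniform variables of the flights begun before the forward trajectory reaches height $h_j-\sqrt d$. Launch and success in layer $j$ are $\mathcal G_{j+1}$-measurable.

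**Lemma 13.** *There is $c_\varepsilon>0$, independent of $L$, such that*
$$
\Pr(j\text{ succeeds}\mid\mathcal G_j)\ge c_\varepsilon^m\Pr(j\text{ has a launch}\mid\mathcal G_j),
$$
$$
\Pr(j\text{ succeeds, with middle state in the backbone}\mid\mathcal G_j)\ge\tfrac12\Pr(j\text{ succeeds}\mid\mathcal G_j).
$$

*Proof.* Condition on $\mathcal G_j$ and on the history up to the first launch. The unknown grains form a Poisson process restricted to grains that miss the path. The outgoing ray meets no known grain.

Apply the Mecke formula to the $2m+3$ new grains. Round grains first hit in a length element $dt$, with normal in $dn$, have intensity at least $c\lambda|\langle v,n\rangle|\,dt\,dn$. So each new grain contributes a factor at least $c\lambda L=c\varepsilon$. The height increases by at least $cL$ along each flight, so the new grains do not obstruct one another's flights. The region required to be empty has volume at most $CmL$. The uniform variables contribute $c_1^{2m+3}$. This proves the first inequality.

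Condition further on success and on the new grains. Inside $O(q)$, away from its boundary, the environment has the form in Lemma 9, with $B$ depending only on $d$. That lemma, applied to the increasing orthant at the middle grain, gives the second inequality. ∎

Choose $\gamma$ so that $c_\varepsilon^m\ge k^{-1/20}$. The probability that every layer has a launch and none succeeds is then at most $\exp(-ck^{1/20})$. Combining this with Lemma 12,
$$
\Pr(\tau\le T,\ \text{no layer succeeds for any sign pattern})\le C_Lk^{-10}. \tag{12}
$$
Finally take $L$ so large that $\alpha\gamma\log L\ge11$. Then
$$
mL^{-\alpha m}\le C_Lk^{-10}. \tag{13}
$$

*Proof of Theorem 3.* Consider trajectories with a cut at time $0$ whose next excursion reaches $|X|_1=2k$. By Kac's inequality, the excursions lasting longer than $T$ have measure at most $\mathbb Q(\ell)/T\le Ck^{-5/2}$.

By (12), the others contain a zigzag, except on a set of measure $C_Lk^{-10}$. Its middle node is not a cut, so it is covered by a block of radius greater than $m$. That block lies in the same excursion, because windows do not cross cuts. By Kac's inequality again, the excursions containing such a block have measure at most $\mathbb Q_J(R_0>m)$. This is at most $C_Lk^{-10}$, by (8) and (13). ∎

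## 6. The invariance principle

We use the following result.

**Theorem 14 ([KV, DFGW]).** *Let $(\xi_n)$ be a stationary, ergodic, reversible Markov chain. Let $Y_{n+1}-Y_n$ be a square integrable antisymmetric function of $(\xi_n,\xi_{n+1})$, with values in $\mathbb R^d$. For every initial law absolutely continuous with respect to the stationary one, $n^{-1/2}(Y_{\lfloor nt\rfloor}-Y_0)$ converges in law to a Brownian motion. Its covariance $\Sigma$ satisfies*
$$
\langle u,\Sigma u\rangle=\inf_{f\text{ bounded}}\mathbb E\big[(\langle u,Y_1-Y_0\rangle+f(\xi_1)-f(\xi_0))^2\big]. \tag{14}
$$

*Proof of Theorem 1.* Let $I$ be the event that the trajectory has a cut with state in $\mathcal C$. It has positive probability, and on it almost surely all cuts lie in $\mathcal C$.

*Convergence on $I$.* Normalize $\mathbb Q$ on the event that there is a cut in $\mathcal C$ at time $0$. Let $Y_n$ be the centre of the grain of the $n$th cut. Let $\xi_n$ be the sign of that cut together with the environment seen from $Y_n$. By Theorem 2, $(\xi_n)$ is stationary and reversible. It is ergodic: an invariant function is constant on the connected set $\mathcal C$, hence a translation invariant function of the environment.

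The environment has no periods, so $Y_{n+1}-Y_n$ is an antisymmetric function of $(\xi_n,\xi_{n+1})$. It is square integrable by Theorem 3. The same bound shows that the largest diameter of the first $n$ excursions is $o(\sqrt n)$ almost surely. By the ergodic theorem, the time of the $n$th cut is asymptotic to $n\bar t$, for a constant $\bar t\in(0,\infty)$.

Under $\mathbb P(\cdot\mid I)$, view the trajectory from its first cut after time $0$. By (1), its law is the stationary one biased by the duration of the preceding excursion. The almost sure statements therefore persist. By (9), the future is the same Markov chain with an absolutely continuous initial law. Theorem 14 gives convergence to a Brownian motion with covariance $\Sigma/\bar t$.

*Nondegeneracy.* Let $u\ne0$, and choose a coordinate $i$ with $u_i\neq0$. For bounded $f$, let $g(a)$ be the inner product of $u$ with the centre of $a$, plus the value of $f$ seen from $a$. For a site $y$, let $\mathcal E_y$ be the sum of $\mathsf c(a,a')(g(a)-g(a'))^2$ over backbone states $a$ of $y$ and all $a'$. Then $\mathbb E\mathcal E_0$ is at most $C_L$ times the expectation in (14).

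For each site $x$ of the infinite open cluster, choose a typical state $a_x\in V_x^+$. Let $x'$ be the next site of the cluster in the $i$th coordinate direction, and join $x$ to $x'$ by a shortest open path. Make all choices translation covariant. Up to an additive term common to all sites, $g(a_x)-L\langle u,x\rangle$ is bounded and stationary. The shift from $x$ to $x'$ preserves the law on the cluster, so
$$
\big|\mathbb E[g(a_{0'})-g(a_0);\,0\text{ in the cluster}]\big|\ge L|u_i|\Pr(0\text{ in the cluster}). \tag{15}
$$

Let $\mathcal N$ be the number of chosen paths through $0$. It has all moments, because the path lengths do. Let $\tilde\pi$ be the minimum of $\pi_y$ over open $y$ with $|y|_1\le1$. Each step of a path corresponds to at most four edges of the network, with the conductance bound of Section 4. By translation invariance and Hölder's inequality, the left side of (15) is at most
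$$
C_L\,\mathbb E\big[\mathcal N\,\tilde\pi^{-1/2}\mathcal E_0^{1/2}\big]\le C_L\,\|\mathcal N\|_4\;\mathbb E[\tilde\pi^{-2};\,0\text{ open}]^{1/4}\,(\mathbb E\mathcal E_0)^{1/2}.
$$
By Lemma 10, $\mathbb E\mathcal E_0$ is bounded below uniformly in $f$. So $\Sigma$ is positive definite.

*The complement of $I$.* By (8), the $\mathbb Q_J$-measure of the event that node $0$ is covered by a block of radius greater than $m$ is at most $CmL^{-\alpha m}$. Hence, by (1),
$$
\mathbb P(\text{some junction in the time interval }[0,t]\text{ is so covered})\le Ct\,mL^{-\alpha m}. \tag{16}
$$
For $t=2T$ this tends to $0$ as $k\to\infty$, by (13).

Fix a sign pattern, and let $J$ be the first layer that succeeds. Given $\delta>0$, choose an event $E$ with $\mathbb P(E\,\triangle\,I^c)<\delta$ that depends only on the initial data, the offset, a bounded part of $\omega$ and finitely many uniform variables. Up to probability $o(1)$, $E$ belongs to $\mathcal G_0$. Summing the second inequality of Lemma 13 over the values of $J$ gives
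$$
\mathbb P(E,\ J<\infty)\le2\,\mathbb P(E,\ J<\infty,\ \text{the middle state lies in the backbone})+o(1).
$$
By (16), the event on the right is contained in $I$ up to probability $o(1)$. So $\mathbb P(I^c,J<\infty)\le3\delta+o(1)$. With (12), this gives $\mathbb P(I^c,\tau\le k^{5/2})\to0$, which is the second claim of the theorem.

It follows that $\mathbf 1_I$ is the limit in probability of $\mathbf 1\{\sup_{t\le T}|X_t|\ge T^{2/5}\}$. Up to a null set, $I$ therefore does not depend on $\varepsilon$ or on the auxiliary randomness, and it is invariant under rotations. Hence $\Sigma/\bar t=\sigma^2\mathrm{Id}$ with $\sigma>0$.

*The probability of $I$.* Keep $\varepsilon$ fixed. Now fix integers $m\ge3/\alpha$ and $n$, and let $L\to\infty$. Reveal the first $n$ flights, their uniform variables and the grains centred within distance $4$ of them.

This is the Boltzmann–Grad limit [Ga, Sp]. By the Mecke formula, the grains hit are distinct with probability tending to one, and the flights divided by $L$ converge to a Markov flight process. The other revealed centres converge to a Poisson process of bounded intensity along these flights. In the limit, each successive group of $2m+3$ collisions forms a zigzag with conditional probability at least $c_\varepsilon^m$, as in Lemma 13. So a zigzag occurs with probability close to one when $n$ is large.

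The number of revealed grains and the total length divided by $L$ are tight. With probability tending to one, the revealed centres are at mutual distance at least $\sqrt L$. Given what was revealed, Lemma 9 therefore applies outside an event of arbitrarily small probability. It puts the middle state of the first zigzag in the backbone with probability at least $1-\vartheta(\varepsilon)$. By (16) with $t=L^2$, the probability that this turn fails to be a cut tends to zero.

Thus $\liminf_{\lambda\to0}\mathbb P(I)\ge1-\vartheta(\varepsilon)$. Since $I$ does not depend on $\varepsilon$, we may let $\varepsilon\to0$. ∎

## 7. Open questions

### Identical balls

Every step except Lemma 12 applies to identical balls. What is missing in that case is a way to exclude a trajectory that explores space only through nearly tangential contacts.

**Question 1.** For identical balls at small density in $d\ge3$, is the diameter of an excursion square integrable?

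A positive answer would give the invariance principle on $I$ by the argument above.

### The exceptional event

Off $I$ we have shown only that the motion is subdiffusive.

**Question 2.** Does $I$ coincide almost surely with the event that the origin lies in an unbounded component of the complement of the grains?

**Question 3.** Does Theorem 1 hold for almost every fixed environment? Does it hold at every density below the percolation threshold of that complement?
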